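\documentclass[12pt]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\title{On the pointwise convergence of Fourier series for singular measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a singular probability measure on the circle. Every $f\in L^2(\mu)$ has a canonical Fourier series $\sum_{n\ge0}a_ne^{inx}$, which converges to $f$ in norm by a theorem of Poltoratski. We show that the analogue of Carleson's theorem is false for these series. For every Ahlfors regular measure of dimension $s\in(0,1)$, such as the middle-third Cantor measure, there is a continuous function whose series diverges at every point of the support. The failure is measured exactly: the maximal operator $S_N^*$ of the first $N$ partial sums satisfies
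\[ c\sqrt{\log N}\le \|S_N^*\|_{L^2(\mu)\to L^2(\mu)}\le C\sqrt{\log N}, \]
and $\log n$ is the optimal Weyl multiplier. The lower bound adapts the tree systems used by Karagulyan and by {\L}aba, Marinelli and Pramanik for the maximal directional Hilbert transform.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent A singular measure need not carry an orthogonal basis of exponentials; the middle-third Cantor measure has none \cite{JP}. Nevertheless, every function that is square integrable against a singular measure has a canonical Fourier series. This expansion was found in the theory of model spaces and rank-one perturbations \cite{Clark,Pol93}, and again in the study of the Kaczmarz algorithm \cite{KM,HW}. The monograph \cite{CMR} gives an account of the function theory behind it.

\vskip0.1in
\noindent Let $\mu$ be a singular probability measure on $\TT=\mathbb R/2\pi\mathbb Z$. The \emph{Fourier coefficients} $a_n=a_n(f)$ of $f\in L^2(\mu)$ and the \emph{partial sums} $S_nf$ are defined recursively, starting from $S_0f=0$, by
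\begin{equation}\label{def-S}
a_n:=\int (f-S_nf)(x)\,e^{-inx}\,d\mu(x),\qquad S_{n+1}f(x):=S_nf(x)+a_ne^{inx}.
\end{equation}
Poltoratski \cite{Pol93} proved that $S_nf\to f$ in $L^2(\mu)$; see also Kwapie\'n and Mycielski \cite{KM}, and Herr and Weber \cite{HW}. Parseval's identity holds in its usual form,
\begin{equation}\label{parseval}
\sum_{n\ge0}|a_n|^2=\int|f|^2\,d\mu .
\end{equation}
We study the maximal operator
\[ S_N^*f(x):=\max_{0\le n\le N}|S_nf(x)|, \]
for which \eqref{parseval} gives only $S_N^*f\le\sqrt N\,\|f\|_{L^2(\mu)}$. Two questions present themselves.
\vskip0.1in
\begin{enumerate}[1.]
\item \emph{Does $S_nf$ converge $\mu$-almost everywhere for every $f\in L^2(\mu)$?}
\vskip0.1in
\item \emph{How fast can $S_N^*f$ grow, and what decay of $a_n$ forces convergence?}
\end{enumerate}
\vskip0.1in
\noindent Question 1 is Lusin's problem for singular measures, and several facts point to a positive answer. The answer is trivially positive for atomic measures. For every singular $\mu$, the series is Abel summable to $f$ at $\mu$-almost every point \cite{Pol93}, and there are corresponding maximal inequalities \cite{Pol03}. Moreover, $\mu$ belongs to a circle of Clark measures whose average is Lebesgue measure, by Aleksandrov's disintegration theorem \cite{CMR}. Carleson's theorem \cite{Carleson} therefore shows that the series converges almost everywhere with respect to almost every member of that family. This says nothing about $\mu$ itself, and we know of no earlier answer to question 1 for a singular continuous measure.

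\vskip0.1in
\noindent We answer question 1 in the negative, and question 2 sharply, for the following measures. Here $B(x,r)$ is the closed arc with centre $x$ and radius $r$.

\begin{defn}\label{cantor-def}
A probability measure $\mu$ on $\TT$ with support $E$ is of \emph{Cantor type} if there are constants $A\ge2$ and $0<s<1$ such that, for every $x\in E$,
\begin{gather}
\mu(B(x,R))\le A(R/r)^s\mu(B(x,r))\qquad\text{for } 0<r\le R, \label{C1}\\
E\cap\{x': r/A\le|x-x'|\le r\}\ne\emptyset\qquad\text{for } 0<r\le1. \label{C2}
\end{gather}
\end{defn}

\noindent Such measures are singular, by Lemma \ref{gap-lemma} below. The class contains every Ahlfors regular measure of dimension $s\in(0,1)$, that is, every measure with $\mu(B(x,r))$ comparable to $r^s$ for $x\in E$ and $r\le1$.

\begin{thm}\label{thm1}
Let $\mu$ be of Cantor type. There are constants $c,C>0$, depending only on $A$ and $s$, such that the following hold for all $N\ge2$.
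\begin{enumerate}[(a)]
\item There is a continuous function $f$ on $E$ with $|f|\le1$ and
\[ S_N^*f(x)\ge c\sqrt{\log N}\qquad\text{for every }x\in E. \]
\item For all $f\in L^2(\mu)$ we have $\|S_N^*f\|_{L^2(\mu)}\le C\sqrt{\log N}\,\|f\|_{L^2(\mu)}$.
\end{enumerate}
\end{thm}

\noindent\emph{Remarks:}
\begin{enumerate}[1.]
\item Part (a) bounds the norm of $S_N^*$ from below on every $L^p(\mu)$, $1\le p\le\infty$, using one test function.
\vskip0.1in
\item For an arbitrary singular probability measure, our argument gives
\begin{equation}\label{general-bound}
\|S_N^*f\|_{L^2(\mu)}\le C\log N\,\|f\|_{L^2(\mu)}
\end{equation}
with an absolute constant. It also gives almost everywhere convergence whenever $\sum|a_n|^2\log^2(n+2)<\infty$. We do not know whether \eqref{general-bound} is sharp in that generality, and we do not characterize the measures for which question 1 has a positive answer.
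\end{enumerate}

\vskip0.1in
\noindent Theorem \ref{thm1} leads to the following description of the pointwise behaviour of the series.

\begin{thm}\label{thm2}
Let $\mu$ be of Cantor type.
\begin{enumerate}[(a)]
\item There is a continuous function on $E$ whose Fourier series diverges unboundedly at every point of $E$. More precisely, let $w_n\ge1$ and $\lambda_n\ge1$ be nondecreasing sequences with $\lambda_n^2w_n=o(\log n)$. Then there is a continuous $f$ on $E$ such that
\[ \sum_{n\ge0}|a_n|^2w_n<\infty\qquad\text{and}\qquad\limsup_{n\to\infty}\frac{|S_nf(x)|}{\lambda_n}=\infty\quad\text{for every }x\in E. \]
\item If $f\in L^2(\mu)$, then $S_nf(x)=o(\sqrt{\log n})$ for $\mu$-almost every $x$. If in addition $\sum|a_n|^2\log(n+2)<\infty$, then $S_nf\to f$ $\mu$-almost everywhere.
\end{enumerate}
\end{thm}

\noindent Thus the Kolmogorov--Seliverstov--Plessner multiplier $\log n$, which Carleson's theorem removes for Lebesgue measure, is exact here. By a theorem of Kahane and Katznelson \cite{KK}, every null set lies in the divergence set of some ordinary Fourier series. That theorem does not apply here, since the series \eqref{def-S} is determined by its sum on $E$. The convergence and divergence results of \cite{Str,DHS} concern different expansions, namely those in orthogonal bases of exponentials for special fractal measures.

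\subsection{Notation and a preliminary reduction}\label{notation}
We write $|x-y|$ for the distance in $\TT$, and $|J|$ for the length of an arc. Positive constants $c,C$ depend only on $A$ and $s$ unless we say otherwise.

\vskip0.1in
\noindent Let $K\sigma(z):=\int(1-ze^{-it})^{-1}d\sigma(t)$ be the Cauchy transform of a measure $\sigma$. Comparing Taylor coefficients, we see that \eqref{def-S} is equivalent to
\[ F(z):=\sum_{n\ge0}a_nz^n=\frac{K(f\mu)(z)}{K\mu(z)},\qquad |z|<1. \]
We use one theorem from this theory, due to Clark \cite{Clark} (see also \cite{CMR}). \emph{If $\mu$ is a singular probability measure, then $\theta:=1-1/K\mu$ is an inner function, and $f\mapsto F$ is a unitary map from $L^2(\mu)$ onto $H^2\ominus\theta H^2$.} This contains \eqref{parseval}.

\vskip0.1in
\noindent Our test functions are built from kernels whose series can be written down. For $\zeta=y+iv$ with $v>0$, put
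\begin{equation}\label{def-k}
k_\zeta(x):=\frac1{1-e^{i(x-\bar\zeta)}}=\frac12+\frac i2\cot\frac{x-\bar\zeta}{2}.
\end{equation}
We call $\zeta$ a \emph{resonance} if $\int k_\zeta\,d\mu=1$, which means that $e^{i\zeta}$ is a zero of $\theta$. Since $k_\zeta-1=e^{i(x-\bar\zeta)}k_\zeta$, induction on $n$ in \eqref{def-S} shows that for a resonance
\begin{equation}\label{eigen}
a_n(k_\zeta)=e^{-nv}e^{-iny},\qquad (k_\zeta-S_nk_\zeta)(x)=e^{-nv}e^{in(x-y)}k_\zeta(x).
\end{equation}
So for $n$ much smaller than $1/v$, the remainder is essentially $k_\zeta$ multiplied by a phase.

\subsection{Overview of the proof}
The lower bound follows the plan of Karagulyan \cite{Kar}, as developed by {\L}aba, Marinelli and Pramanik \cite{LMP}; it goes back to Nikishin and Ulyanov \cite{NU}. In that plan, Haar-like functions are attached to the vertices of a tree of height $m$ and placed at separated frequencies. Their sum has size $\sqrt m$. At each point, however, some member of the given family of operators adds the terms on the corresponding ray without cancellation, and so produces size $m$.

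\vskip0.1in
\noindent The first component of our proof is geometric, and locates such a tree in the present problem. Every short gap $J$ of $E$ contains the real part $y_J$ of a resonance whose imaginary part is far smaller than $|J|$. This is Lemma \ref{resonance-lemma}, proved in Section \ref{geometric-section}. After normalization, the corresponding kernel is negative to the left of $J$, positive to the right, and small far away. For the middle-third measure the gaps form a binary tree, and the points $y_J$ appear on the circle in the order given by the permutation $\sigma$ of \cite{LMP}.

\vskip0.1in
\noindent The second component is combinatorial and occupies Section \ref{tree-section}. In \cite{Kar,LMP}, the cancellation along a ray is removed by cutting the permuted sum. Here it is removed by the phases $e^{in(x-y_J)}$ in \eqref{eigen}. Their frequencies are lacunary along the ray of $x$, so the classical nested interval argument for lacunary series \cite{Zyg} selects a suitable $n$. In place of the moment estimates of \cite{LMP}, we choose each coefficient perpendicular, in the complex plane, to the sum over the earlier heights. This familiar device from martingale theory gives a uniform bound $C\sqrt m$.

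\vskip0.1in
\noindent The third component, in Section \ref{norm-section}, is the upper bound. We dominate $S_N^*$ by a positive operator with respect to the weight $|1-\theta|^2$ and apply a Schur test. The use of this weight, and the $A_2$ condition relating it to $\mu$, are standard in the theory of model spaces; compare Nazarov and Volberg \cite{NV}.

\section{Gaps and tree systems}\label{tree-section}

\subsection{Gaps}
Throughout this section $\mu$ is of Cantor type. A \emph{gap} is a component $J$ of $\TT\setminus E$. We denote its left endpoint by $x_J$, so that $x_J\in E$.

\begin{lemma}\label{gap-lemma}
\begin{enumerate}[(a)]
\item If $0<r\le R$, then an $r$-separated subset of $E\cap B(x,R)$ has at most $C(R/r)^s$ points. In particular, $E$ has Lebesgue measure zero.
\item There is $\kappa_0\in(0,1)$ such that, for all $x\in E$ and $0<D\le1$, the arc $B(x,D)$ contains a gap $J$ with $\kappa_0D\le|J|\le D$.
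\item For $x\in E$, $r>0$ and $q\ge1$,
\[ \int\frac{d\mu(t)}{(r+|t-x|)^q}\le C\,\frac{\mu(B(x,r))}{r^q}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) As $y$ runs over the separated set, the arcs $B(y,r/3)$ are disjoint subsets of $B(x,2R)$. Since $B(x,2R)\subset B(y,3R)$, condition \eqref{C1} shows that each carries at least a fraction $A^{-1}(r/9R)^s$ of the measure of $B(x,2R)$. This gives the count. It follows that $E$ is covered by $Cr^{-s}$ arcs of radius $r$, and so is a null set.

(b) By \eqref{C2} there is an arc $I$ of length $\ell\in[D/A,D]$ joining $x$ to another point of $E$. Let $\rho$ be the length of the longest gap in $I$. Starting from $x$, pass repeatedly to the first point of $E\cap I$ that is at least $\rho$ further on. Each step has length at most $2\rho$, so we obtain at least $\ell/2\rho$ points that are $\rho$-separated. By (a), $\ell/2\rho\le C(\ell/\rho)^s$. Hence $\rho\ge c\ell$.

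(c) By \eqref{C1}, the integral is at most $Cr^{-q}\mu(B(x,r))\sum_{j\ge0}2^{j(s-q)}$.
\end{proof}

\subsection{Tree systems}
Fix $\kappa_1,D_0\in(0,\frac12]$. Suppose that every gap with $|J|\le D_0$ has a marked point $y_J\in J$ satisfying $\dist(y_J,E)\ge\kappa_1|J|$. Constants in the rest of this section may also depend on $\kappa_1$. We put $\kappa:=\kappa_0\kappa_1$ and $\beta:=(1-s)/2$.

\vskip0.1in
\noindent For $0<D\le D_0$, let $\G(D)$ be the family of all gaps with $\kappa_0D\le|J|\le D$. For $J\in\G(D)$ define the real function
\[ h_J(x):=\frac D2\cot\frac{x-y_J}{2},\qquad\text{so that}\qquad |h_J(x)|\le\frac{D}{|x-y_J|}. \]
The points $y_J$, $J\in\G(D)$, lie at distance at least $\kappa D$ from $E$ and from each other. The endpoints $x_J$ are $\kappa_0D$-separated points of $E$. By Lemma \ref{gap-lemma}(a), at most $C2^{js}$ of the $y_J$ lie within $2^jD$ of a given point, for each $j\ge0$. Consequently
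\begin{equation}\label{sum-bound}
\#\G(D)\le CD^{-s},\qquad \sum_{J\in\G(D)}\Bigl(\frac{D}{|x-y_J|}\Bigr)^q\le C\quad\text{for }x\in E,\ q\ge1-\beta,
\end{equation}
where we used $1-\beta>s$.

\vskip0.1in
\noindent Assign weights $\alpha_J\in\{1,2,3\}$ to the gaps of $\G(D)$, so that distinct gaps which are consecutive in the cyclic order of $\G(D)$ get different weights. Complex numbers $c_J$ will be called \emph{admissible} if $|c_J|=\alpha_J$.

\begin{defn}
Let $Q>\max(2,1/\kappa_0)$ and $D_1\le\min(D_0,1/Q)$. Put $D_l:=Q^{1-l}D_1$ and $\G_l:=\G(D_l)$. The family $\{h_J: J\in\G_l,\ 1\le l\le m\}$ is a \emph{tree system} of height $m$ and ratio $Q$.
\end{defn}

\noindent The families $\G_l$ are disjoint, and we think of the members of $\G_l$ as the vertices at height $l$. The ray of a point $x\in E$ consists of the gaps nearest to $x$ at the successive heights.

\begin{lemma}\label{bounded-lemma}
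Every tree system of height $m$ has admissible coefficients such that
\[ \Bigl|\sum_{l=1}^m\sum_{J\in\G_l}c_Jh_J(x)\Bigr|\le C\sqrt m\qquad\text{for all }x\in E. \]
\end{lemma}

\begin{proof}
Write $H_l:=\sum_{J\in\G_l}c_Jh_J$ and $M_l:=H_1+\dots+H_l$, with $M_0:=0$. We proceed by induction on $l$, choosing for each $J\in\G_l$ a number $c_J$ of modulus $\alpha_J$ with
\begin{equation}\label{perp}
\re\bigl(c_J\overline{M_{l-1}(x_J)}\bigr)=0.
\end{equation}
By \eqref{sum-bound}, $|H_j|\le C$ on $E$. Suppose that $x,x'\in E$ and $|x-x'|\le\kappa D_j/2$. For $J\in\G_j$, the mean value theorem gives $|h_J(x)-h_J(x')|\le C|x-x'|D_j/|x-y_J|^2$. Summing over $J$, we get $|H_j(x)-H_j(x')|\le C|x-x'|/D_j$. Together, these bounds show that $|H_j(x)-H_j(x')|\le C(|x-x'|/D_j)^\beta$ for all $x,x'\in E$. Summing a geometric series in $j<l$,
\[ |M_{l-1}(x)-M_{l-1}(x')|\le C\bigl(|x-x'|/D_l\bigr)^\beta,\qquad x,x'\in E. \]
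For $x\in E$ and $J\in\G_l$ we have $|x-x_J|\le C|x-y_J|$. Since $h_J$ is real, \eqref{perp} and \eqref{sum-bound} give
\begin{align*}
\bigl|\re\bigl(H_l(x)\overline{M_{l-1}(x)}\bigr)\bigr|
&\le 3\sum_{J\in\G_l}|h_J(x)|\,|M_{l-1}(x)-M_{l-1}(x_J)|\\
&\le C\sum_{J\in\G_l}\Bigl(\frac{D_l}{|x-y_J|}\Bigr)^{1-\beta}\le C.
\end{align*}
Hence $|M_l(x)|^2\le|M_{l-1}(x)|^2+C$, and the lemma follows.
\end{proof}

\subsection{Choice of the index $n$}
The next lemma plays the role of the rearrangement lemma for signed tree systems in \cite{Kar,LMP}.

\begin{lemma}\label{index-lemma}
There is an integer $Q$, depending only on $A,s,\kappa_1$, with the following property. For every tree system of height $m$ and ratio $Q$, all admissible coefficients, and every $x\in E$, there is an integer $0\le n\le Q/D_m$ such that
\[ \re\sum_{l=1}^m\sum_{J\in\G_l}c_Jh_J(x)e^{in(x-y_J)}\ge\frac m{100}. \]
\end{lemma}

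\begin{proof}
Fix $x\in E$, and let $\xi_J\in(-\pi,\pi]$ be the representative of $x-y_J$. We first consider a single scale $D\le D_0$. For real $t$, set
\[ G_D(t):=\re\sum_{J\in\G(D)}c_Jh_J(x)e^{it\xi_J}=\sum_{J\in\G(D)}A_J\cos(t\omega_J+\phi_J). \]
Here $\omega_J:=|\xi_J|\ge\kappa D$, the $\phi_J$ are real, and $A_J:=\frac12\alpha_JD\cot(\omega_J/2)$. By \eqref{sum-bound}, $\sum A_J\le C$. We claim that there are constants $K\ge1\ge\eta>0$ such that
\begin{equation}\label{claim}
\text{every interval of length } \frac KD \text{ contains one of length } \frac{\eta}{D} \text{ on which } G_D\ge\frac1{100}.
\end{equation}

\noindent Let $J_1$ minimize $\omega_J$. Lemma \ref{gap-lemma}(b) gives $\omega_{J_1}\le D$. Let $J_2$ minimize $\omega_J$ among the gaps for which $\xi_J$ has the opposite sign, if there are any. Then $J_1$ and $J_2$ are consecutive, and every other gap satisfies $\omega_J\ge\omega_{J_1}+\kappa D$. We single out a gap $J_*$ as follows.
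\begin{itemize}
\item If $J_2$ does not exist, or if $\omega_{J_2}\ge\omega_{J_1}+\kappa D/10$, put $J_*:=J_1$.
\item Otherwise $\omega_{J_1}\le\omega_{J_2}\le1.1\,\omega_{J_1}$. Let $J_*$ be whichever of $J_1,J_2$ has the larger weight, and call the other one $J'$. The two weights have ratio at least $3/2$. The two cotangents have ratio at most $1.2$, because $0.97\le\frac\omega2\cot\frac\omega2\le1$ for $0<\omega\le0.55$. Hence $A_{J'}\le0.8\,A_{J_*}$.
\end{itemize}
In both cases $A_{J_*}\ge\frac12$. Also $|\omega_J-\omega_{J_*}|\ge\kappa D/10$ for all $J$ other than $J_*$ and $J'$.

\vskip0.1in
\noindent Now average $G_D(t)\bigl(1+\cos(t\omega_{J_*}+\phi_{J_*})\bigr)$ over an interval $I$ of length $K/D$, expanding each product of cosines as a sum. The constant term coming from $J_*$ is $A_{J_*}/2$. In the second case, the term of frequency $\omega_{J'}-\omega_{J_*}$ contributes at least $-0.4\,A_{J_*}$. All other terms have frequencies of modulus at least $\kappa D/10$, so their total contribution has modulus at most $C/K$. For $K$ large, the average is therefore at least $\frac1{20}-\frac CK\ge\frac1{25}$. The second factor takes values in $[0,2]$, so $G_D\ge\frac1{50}$ at some point of $I$. Finally, by \eqref{sum-bound},
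\[ |G_D(t)-G_D(t')|\le C\sum_{J\in\G(D)}\frac{D}{\omega_J}\bigl(\omega_J|t-t'|\bigr)^\beta\le C\bigl(D|t-t'|\bigr)^\beta. \]
This proves \eqref{claim} for a small enough $\eta$.

\vskip0.1in
\noindent Choose an integer $Q>\max(2,1/\kappa_0,K/\eta)$. Apply \eqref{claim} with $D=D_m$ to the interval $[0,K/D_m]$. The resulting subinterval has length $\eta/D_m\ge K/D_{m-1}$, so we can apply \eqref{claim} inside it with $D=D_{m-1}$, and so on. After $m$ steps we have an interval on which $G_{D_l}\ge\frac1{100}$ for all $1\le l\le m$. Its length is $\eta/D_1\ge\eta Q>1$, so it contains an integer $n$.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\noindent We state three ingredients and deduce the theorems from them. The ingredients are proved in the three remaining sections.

\subsection{The ingredients of the proof}

\begin{prop}\label{test-prop}
Let $\mu$ be of Cantor type. For all sufficiently large $m$ there are an integer $N=N(m)$, increasing in $m$ and satisfying $cm\le\log N\le Cm$, and a continuous function $f$ on $E$, such that:
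\begin{enumerate}[(a)]
\item $|f|\le C\sqrt m$ on $E$;
\item $S_N^*f\ge cm$ on $E$;
\item $|a_n(f)|\le Ce^{-cn/N^2}$ for all $n\ge0$.
\end{enumerate}
\end{prop}

\begin{prop}\label{upper-prop}
\begin{enumerate}[(a)]
\item The estimate \eqref{general-bound} holds for every singular probability measure.
\item Let $\mu$ be of Cantor type and $f\in L^2(\mu)$. There is a function $\mathcal F\ge0$ on $E$, with $\|\mathcal F\|_{L^2(\mu)}\le C\|f\|_{L^2(\mu)}$, such that $S_N^*f\le C\sqrt{\log N}\,\mathcal F$ on $E$ for all $N\ge2$. Moreover, $S_N^*f(x)=o(\sqrt{\log N})$ whenever $\mathcal F(x)<\infty$.
\end{enumerate}
\end{prop}

\begin{lemma}\label{resonance-lemma}
Let $\mu$ be of Cantor type. There are constants $\kappa_1,D_0\in(0,\frac12]$ such that, for every gap $J$ with $|J|\le D_0$, there is a resonance $\zeta_J=y_J+iv_J$ with
\[ y_J\in J,\qquad \dist(y_J,E)\ge\kappa_1|J|,\qquad c|J|^2\le v_J\le C|J|^{2-s}. \]
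\end{lemma}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm1}]
Part (b) is contained in Proposition \ref{upper-prop}(b). For (a), bounded values of $N$ are handled by $f=1$, for which $S_1f=1$. For large $N$, take the largest $m$ with $N(m)\le N$, so that $\log N\le Cm$. Then divide the function of Proposition \ref{test-prop} by $C\sqrt m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(a) In this part, constants may depend on the sequence $(w_n)$. Note that $w_n\le C\log(n+2)$. Let $f$ and $N$ be as in Proposition \ref{test-prop}. By \eqref{parseval} and parts (a) and (c) of that proposition,
\[ \sum_{n\ge0}|a_n(f)|^2w_n\le Cm\,w_{N^3}+C\sum_{n>N^3}e^{-cn/N^2}\log(n+2)\le Cm\,w_{N^3}. \]
Hence, for a large enough $C$, the function $g:=f/(C\sqrt{m\,w_{N^3}})$ satisfies
\begin{equation}\label{g-props}
|g|\le1,\qquad\sum_n|a_n(g)|^2w_n\le1,\qquad\sum_n|a_n(g)|<\infty .
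\end{equation}
It also satisfies
\[ \frac{\min_ES_N^*g}{\lambda_N}\ge c\Bigl(\frac{\log N^3}{\lambda_{N^3}^2w_{N^3}}\Bigr)^{1/2}\longrightarrow\infty\qquad\text{as }m\to\infty. \]
Put $N_0:=1$. For $k\ge1$ set $\epsilon_k:=2^{-k}/N_{k-1}$. We can then choose inductively $N_k>N_{k-1}$ and a continuous $g_k$ obeying \eqref{g-props} such that
\[ \epsilon_kS_{N_k}^*g_k\ge k\lambda_{N_k}+1+\sum_{j<k}\epsilon_j\sum_n|a_n(g_j)|\qquad\text{on }E. \]
The function $g_\infty:=\sum_k\epsilon_kg_k$ is continuous, and $\sum|a_n(g_\infty)|^2w_n\le1$ by Minkowski's inequality. For $j>k$ we have $S_{N_k}^*g_j\le N_k$, and $\sum_{j>k}\epsilon_jN_k\le1$. Therefore $S_{N_k}^*g_\infty\ge k\lambda_{N_k}$ on $E$ for every $k$. Since $\lambda_n$ is nondecreasing, $g_\infty$ is the required function.

\vskip0.1in
\noindent (b) The first assertion follows from Proposition \ref{upper-prop}(b). For the second, let $n_k:=2^{2^k}$ and $r_k:=e^{-in_kx}(f-S_{n_k}f)$. By \eqref{def-S}, $a_j(r_k)=a_{n_k+j}(f)$ for all $j\ge0$. Thus
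\[ \|r_k\|_{L^2(\mu)}^2=\sum_{n\ge n_k}|a_n|^2,\qquad \max_{n_k\le n\le n_{k+1}}|f-S_nf|\le|r_k|+S_{n_{k+1}}^*r_k. \]
Theorem \ref{thm1}(b) now gives
\[ \sum_k\int\max_{n_k\le n\le n_{k+1}}|f-S_nf|^2\,d\mu\le C\sum_k2^k\sum_{n\ge n_k}|a_n|^2\le C\sum_n|a_n|^2\log(n+2)<\infty. \]
So the maxima tend to zero almost everywhere. Using \eqref{general-bound} in place of Theorem \ref{thm1}(b) replaces $2^k$ by $4^k$, and proves the convergence statement in Remark 2.
\end{proof}

\section{Proof of Proposition \ref{test-prop}}

\subsection{The construction}
Mark the gaps with the points $y_J$ of Lemma \ref{resonance-lemma}, and let $Q$ be given by Lemma \ref{index-lemma}. For large $m$ put
\[ L:=\Bigl\lceil\frac{2m}{1-s}\Bigr\rceil,\qquad D_l:=Q^{-L-l}\quad(1\le l\le m),\qquad N:=Q/D_m=Q^{L+m+1}. \]
Then $N$ increases with $m$, $\log N$ is comparable to $m$, and
\begin{equation}\label{params}
D_l^{1-s}\le Q^{-2m},\qquad ND_l\le Q^m\qquad(1\le l\le m).
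\end{equation}
These scales define a tree system of height $m$ and ratio $Q$. Let $c_J$ be the coefficients supplied by Lemma \ref{bounded-lemma}, and set
\[ f_J:=-iD_l\,k_{\zeta_J}\quad(J\in\G_l),\qquad f:=\sum_{l=1}^m\sum_{J\in\G_l}c_Jf_J. \]
This is a finite sum of continuous functions.

\subsection{Comparison with the tree system}
Let $x\in E$ and $J\in\G_l$. By \eqref{def-k},
\[ f_J(x)=-\frac{iD_l}2+\frac{D_l}2\cot\frac{x-y_J+iv_J}{2}. \]
Since $|\sin(a+ib)|\ge|\sin a|$ for real $a,b$, integrating the derivative of the cotangent along a vertical segment gives
\[ |f_J(x)-h_J(x)|\le CD_l+\frac{CD_lv_J}{|x-y_J|^2}\le CD_l+CD_l^{1-s}\Bigl(\frac{D_l}{|x-y_J|}\Bigr)^2. \]
By \eqref{sum-bound} and \eqref{params},
\begin{equation}\label{err1}
\sum_{J\in\G_l}|f_J(x)-h_J(x)|\le CD_l^{1-s}\le CQ^{-2m}.
\end{equation}
For $0\le n\le N$ we have $1-e^{-nv_J}\le CND_l^{2-s}\le CQ^{-m}$, again by \eqref{params}. Combining this with \eqref{eigen}, \eqref{sum-bound} and \eqref{err1}, we obtain
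\begin{equation}\label{err2}
\sum_{J\in\G_l}\bigl|(f_J-S_nf_J)(x)-e^{in(x-y_J)}h_J(x)\bigr|\le CQ^{-m}.
\end{equation}

\subsection{Conclusion}
Part (a) follows from Lemma \ref{bounded-lemma} and \eqref{err1}.

\vskip0.1in
\noindent For (b), fix $x\in E$ and let $n\le N$ be the index given by Lemma \ref{index-lemma}. By \eqref{err2},
\[ \re(f-S_nf)(x)\ge\frac m{100}-CmQ^{-m}. \]
Together with (a), this gives $|S_nf(x)|\ge m/200$ once $m$ is large.

\vskip0.1in
\noindent For (c), note that $v_J\ge cD_m^2\ge cN^{-2}$ for every gap in the system. By \eqref{eigen} and \eqref{sum-bound},
\[ |a_n(f)|\le3e^{-cn/N^2}\sum_{l=1}^mD_l\,\#\G_l\le Ce^{-cn/N^2}. \]
This completes the proof. \qed

\section{Norm estimate: Proof of Proposition \ref{upper-prop}}\label{norm-section}

\subsection{A positive majorant}
In this subsection and the next, $\mu$ is any singular probability measure and all constants are absolute. Let $F$ and $\theta$ be as in Section \ref{notation}. We write $F(y)$ and $\theta(y)$ for their boundary values at $e^{iy}$.

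\vskip0.1in
\noindent Since $F$ is orthogonal to $z^n\theta$ for every $n\ge0$,
\[ a_n=\frac1{2\pi}\int_\TT F(y)\,\overline{(1-\theta(y))}\,e^{-iny}\,dy. \]
The usual bound for the Dirichlet kernel then gives, for every $x\in\TT$,
\begin{equation}\label{majorant}
S_N^*f(x)\le C\int_\TT\frac{|F(y)|\,|1-\theta(y)|}{|x-y|+1/N}\,dy.
\end{equation}
Let $d\nu:=|1-\theta(y)|^2dy$. We claim that
\begin{equation}\label{A2}
\mu(B(x,r))\,\nu(B(x,r))\le Cr^2\qquad\text{for all }x\in\TT,\ r>0.
\end{equation}
This is clear for $r>1$. For $r\le1$ put $z:=(1-r/2)e^{ix}$, and let $P\mu(z)$ be the Poisson integral of $\mu$. Then $2\re K\mu(z)=1+P\mu(z)$. On the circle we have $|1-\theta|^2=2\re(1-\theta)$, so the Poisson integral of this function at $z$ equals
\[ 2\re\frac1{K\mu(z)}\le\frac2{\re K\mu(z)}\le\frac4{P\mu(z)}. \]
The Poisson kernel at $z$ is at least $c/r$ on $B(x,r)$, and \eqref{A2} follows.

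\subsection{Proof of part (a)}
By \eqref{majorant}, $S_N^*f(x)$ is bounded by a constant times a sum of $O(\log N)$ terms of the form
\[ U_r(x):=\frac1r\int_{B(x,r)}|F|\,|1-\theta|\,dy, \]
where $r=2^{-j}\pi$. For $x$ in the support of $\mu$, the Cauchy--Schwarz inequality and \eqref{A2} give
\[ U_r(x)^2\le\frac{C}{\mu(B(x,r))}\int_{B(x,r)}|F|^2dy. \]
Each arc $B(y,r)$ is the union of two arcs of length $r$. Each of these is contained in $B(x,r)$ for every one of its points $x$. Hence $\int_{B(y,r)}\mu(B(x,r))^{-1}d\mu(x)\le2$. By Fubini's theorem and \eqref{parseval}, $\|U_r\|_{L^2(\mu)}\le C\|f\|_{L^2(\mu)}$. Summing over $r$ proves \eqref{general-bound}.

\subsection{Proof of part (b)}
Now let $\mu$ be of Cantor type. For $y\notin E$ put $V(y):=\int|t-y|^{-1}d\mu(t)$. We first show that
\begin{equation}\label{V-bound}
\int_{B(x,R)}V\,d\nu\le CR\qquad\text{for }x\in E,\ 0<R\le\pi.
\end{equation}
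As $E$ is a null set, it suffices to sum the contributions of the sets
\[ Y_j:=\{y\in B(x,R): r_j/2<\dist(y,E)\le r_j\},\qquad r_j:=2^{-j}R,\quad j\ge0. \]
Take a maximal $r_j$-separated subset $\{x_i\}$ of $E\cap B(x,2R)$. By Lemma \ref{gap-lemma}(a) it has at most $C2^{js}$ points, and the arcs $B(x_i,2r_j)$ cover $Y_j$. If $y\in Y_j\cap B(x_i,2r_j)$ and $t\in E$, then $r_j+|t-x_i|\le7|t-y|$. So Lemma \ref{gap-lemma}(c) gives $V(y)\le C\mu(B(x_i,2r_j))/r_j$. By \eqref{A2}, the integral of $V\,d\nu$ over $Y_j\cap B(x_i,2r_j)$ is at most $Cr_j$. Thus $Y_j$ contributes at most $C2^{j(s-1)}R$, which proves \eqref{V-bound}.

\vskip0.1in
\noindent Decomposing dyadically in $|x-y|$, we deduce that
\begin{equation}\label{V-log}
\int_\TT\frac{V(y)\,d\nu(y)}{|x-y|+1/N}\le C\log N,\qquad x\in E,\ N\ge2.
\end{equation}
For $\delta>0$ define
\[ \mathcal F_\delta(x)^2:=\int_{B(x,\delta)}\frac{|F(y)|^2}{V(y)\,|x-y|}\,dy,\qquad\mathcal F:=\mathcal F_\pi. \]
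By Fubini's theorem, the definition of $V$, and \eqref{parseval},
\[ \int\mathcal F^2d\mu=\int_\TT|F|^2dy=2\pi\|f\|_{L^2(\mu)}^2. \]
The Cauchy--Schwarz inequality and \eqref{V-log} bound the part of the integral in \eqref{majorant} over $B(x,\delta)$ by $C\sqrt{\log N}\,\mathcal F_\delta(x)$. Taking $\delta=\pi$ gives the required pointwise estimate.

\vskip0.1in
\noindent For smaller $\delta$, the rest of the integral is at most $C\delta^{-1}\|f\|_{L^2(\mu)}$. Hence
\[ \limsup_{N\to\infty}\frac{S_N^*f(x)}{\sqrt{\log N}}\le C\mathcal F_\delta(x). \]
If $\mathcal F(x)<\infty$, the right side tends to zero with $\delta$. \qed

\section{Proof of Lemma \ref{resonance-lemma}}\label{geometric-section}

\noindent Put
\[ \Phi(\zeta):=\int\cot\frac{t-\zeta}{2}\,d\mu(t). \]
This function is holomorphic away from $E$ and real on the gaps. By \eqref{def-k}, a point $\zeta$ of the upper half-plane is a resonance exactly when $\Phi(\zeta)=i$. We first find a zero of $\Phi$ well inside the gap, and then perturb it.

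\vskip0.1in
\noindent Let $J$ be a gap of length $\ell\le\frac12$, and put $M:=\mu(B(x_J,\ell))$. By \eqref{C1} with $R=\pi$,
\begin{equation}\label{M-bounds}
c\,\ell^s\le M\le1.
\end{equation}
Consider $y=x_J+\eta\ell$ with $0<\eta\le\frac12$. The integrand of $\Phi(y)$ is positive only when $t-y\in(0,\pi)$ modulo $2\pi$. For such $t\in E$ we have $|t-y|\ge\ell/2$, and hence $\ell+|t-x_J|\le4|t-y|$. By Lemma \ref{gap-lemma}(c), these points contribute at most $CM/\ell$.

\vskip0.1in
\noindent On the other hand, the points $t\in E\cap B(x_J,\eta\ell)$ satisfy $-2\eta\ell\le t-y\le-\eta\ell$. By \eqref{C1}, their total mass is at least $A^{-1}\eta^sM$. Therefore
\[ \Phi(x_J+\eta\ell)\le\frac M\ell\bigl(C-c\,\eta^{s-1}\bigr). \]
Since $s<1$, this is negative for some fixed $\eta=\eta_0\in(0,\frac12)$. The same argument at the other endpoint shows that $\Phi(x_J+(1-\eta_0)\ell)>0$. So $\Phi$ has a zero $y_0\in J$ with $\dist(y_0,E)\ge\eta_0\ell$.

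\vskip0.1in
\noindent If $|\zeta-y_0|\le\eta_0\ell/2$ and $t\in E$, then $|\sin\frac{t-\zeta}2|\ge c(\ell+|t-x_J|)$. We have $\Phi'(\zeta)=\frac12\int\sin^{-2}\frac{t-\zeta}2\,d\mu(t)$, so Lemma \ref{gap-lemma}(c) gives
\[ cM\ell^{-2}\le\Phi'(y_0)\le CM\ell^{-2},\qquad|\Phi''(\zeta)|\le CM\ell^{-3}\quad\text{for }|\zeta-y_0|\le\eta_0\ell/2. \]
The lower bound here comes from the points $t\in B(x_J,\ell)$. Put $\rho:=1/\Phi'(y_0)$. By \eqref{M-bounds},
\[ c\,\ell^2\le\rho\le C\ell^{2-s}. \]
If $\ell\le D_0$ with $D_0$ small enough, then $3\rho\le\eta_0\ell$. Thus the closed disc $\Delta$ with centre $y_0+i\rho$ and radius $\rho/2$ lies in the region where the bound on $\Phi''$ holds. On the boundary of $\Delta$,
\[ \Bigl|\frac{\zeta-y_0}{\rho}-i\Bigr|=\frac12,\qquad\Bigl|\Phi(\zeta)-\frac{\zeta-y_0}{\rho}\Bigr|\le CM\ell^{-3}\rho^2\le\frac{C\ell}{M}\le C\ell^{1-s}<\frac12, \]
after decreasing $D_0$ if necessary. By Rouch\'e's theorem, $\Phi-i$ has a zero $\zeta_J=y_J+iv_J$ in $\Delta$. It satisfies $\rho/2\le v_J\le3\rho/2$ and $|y_J-y_0|\le\rho/2$. This proves the lemma with $\kappa_1=\eta_0/2$. \qed

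\end{document}
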